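# The Boltzmann–Grad limit for hard spheres in a vessel with thermal walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Boltzmann equation with Maxwell's diffuse reflection condition from hard-sphere dynamics in a uniformly convex vessel. The time interval and the number of collisions per particle are arbitrary. The wall temperature may vary by a small amount, and the Gaussian tail of the solution must not be much hotter than the wall. The proof adds a weak annihilation mechanism to the gas, analyses the resulting grand canonical hierarchy, and then shows that with high probability no particle is ever annihilated.

## 1. The problem and the result

Let $\Omega=\{\xi<0\}\subset\mathbb R^3$ be nonempty and bounded, with $\xi\in C^3(\mathbb R^3)$ and $D^2\xi\ge cI$ for some $c>0$. Let $\nu$ be the outer normal, and let the wall temperature $\Theta:\partial\Omega\to(0,\infty)$ be measurable. Put
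$$M(v)=e^{-|v|^2/2},\qquad M_\theta(v)=M(v)e^{\theta|v|^2},\qquad m_x(v)=\frac{e^{-|v|^2/2\Theta(x)}}{2\pi\Theta(x)^2}.$$

Spheres of diameter $\varepsilon$, with centres in $\overline\Omega$, move freely and collide elastically. When a centre reaches $x\in\partial\Omega$, its velocity is instantly replaced by an independent sample from $m_x(v)(v\cdot\nu)_-\,dv$. If infinitely many events accumulate, we declare the configuration empty from then on.

Let $\mu=\varepsilon^{-2}$. The initial configuration is a Poisson process of intensity $\mu f_0$, conditioned to have no overlaps. With $z=(x,v)$, the correlation functions are defined by
$$\mathbb E\sum_{i_1,\dots,i_k\text{ distinct}}\varphi(z_{i_1}(t),\dots,z_{i_k}(t))=\mu^k\int\varphi\,F_k(t).$$

The expected limit solves
$$\begin{aligned}
&(\partial_t+v\cdot\nabla_x)f=Q(f,f):=\int((v_*-v)\cdot\omega)_+(f'f_*'-ff_*)\,d\omega\,dv_*,\qquad f(0)=f_0,\\
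&f(t,x,v)=m_x(v)\int f(t,x,w)(w\cdot\nu)_+\,dw\qquad(x\in\partial\Omega,\ v\cdot\nu<0),
\end{aligned}\tag{1}$$
where $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. By a *solution* we mean a nonnegative continuous function on $[0,T]\times\Omega\times\mathbb R^3$ that satisfies the equation along almost every characteristic, and whose boundary limits satisfy the wall condition almost everywhere.

**Theorem.** *For every $\Omega$ as above and every $T<\infty$ there is $\theta_0=\theta_0(\Omega,T)>0$ with the following property. Suppose that $|\Theta-1|\le\theta_0$, and that $f$ is a solution of (1) with $f\le KM_{\theta_0}$ for some $K<\infty$. Then, as $\varepsilon\to0$, the particle system has finitely many events in $[0,T]$ with probability tending to one, and for every $k$*
$$\sup_{t\le T}\|F_k(t)-f(t)^{\otimes k}\|_{L^1}\longrightarrow0 .$$

The constant $K$ is arbitrary and $\theta_0$ does not depend on it, so the mean free path may be as short as we like. The theorem covers, for example, the heat-conducting steady states of Esposito, Guo, Kim and Marra [9] in a smooth uniformly convex vessel, when $\Theta$ is continuous and close enough to $1$ (depending on $T$). Large temperature differences and non-convex vessels are not covered, and no rate is claimed.

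### Previous results

Lanford [2] proved the limit without walls for a fraction of a mean free time; see also [3]. Deng, Hani and Ma [4] reached the whole lifespan of a regular solution, in $\mathbb R^d$ and on the torus. Long-time results for interaction potentials followed in 2026 [5, 6]. None of these works has a boundary.

With a boundary, the known theorems are for short times and for flat walls that conserve energy. Dolmaire [7] treats specular reflection in a half-space. Le Bihan [8] treats a slab whose walls randomize the direction and preserve the speed. He explains why the usual argument does not seem to adapt to thermal walls, notes that even the well-posedness of that particle dynamics is unknown, and leaves curved domains open. To my knowledge the theorem above is new even for short times and constant wall temperature.

### Method

The starting point is the annihilating gas of Lods, Nota and Pezzotti [1]. In the grand canonical formalism, removing pairs of particles leaves the BBGKY hierarchy in its usual form, because the terms containing $F_{k+2}$ cancel [1, Proposition 3.1]. We use annihilation as a regularization. It makes the dynamics well defined, bounds the number of collisions, and destroys groups of particles that travel together.

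We expand centred correlation functions, the correlation errors of [10, 11], backward in time. Each leaf of the resulting forest pays a small factor, and forests with few leaves occupy a small volume of time parameters. Recollisions never have to be enumerated.

From [4] we take the idea of expanding only the errors and of using time layers with decreasing polylogarithmic orders, but we use none of its results. Backward clusters are taken from [12]. The convexity estimates are of the type in [13].

**Conventions.** Constants $C,c$ may depend on $\Omega,T,K,\theta_0$ unless stated otherwise, and $\varepsilon$ is always sufficiently small. Inequalities between densities hold almost everywhere.

## 2. The annihilating gas

Set
$$\alpha=\varepsilon^3,\qquad\gamma=\varepsilon^{-0.05},\qquad\kappa=\varepsilon^{0.4},\qquad\rho=\varepsilon^{0.97},$$
$$a(z)=\mathbf 1\{\operatorname{dist}(x,\partial\Omega)\le\rho,\ |v|\le\kappa\},\qquad a(z,z_*)=\mathbf 1\{|x-x_*|\le\rho,\ |v-v_*|\le\kappa\}.$$
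We add three rules to the dynamics:

- A colliding pair is removed with probability $\alpha$.
- A particle hitting the wall is removed with probability $\alpha$.
- Each set $I$ of one or two particles is removed at rate $\gamma a(z_I)$.

Until the last step of the proof, $F_k$ refers to this gas. We put $F_0=1$, extend $F_k$ by zero to overlapping configurations, and extend $F_k$ and $f$ by zero outside the vessel.

The initial particle number $N$ is at most $C\varepsilon^{-3}$. The number of collisions and wall hits is dominated by a sum of $N$ geometric variables of mean $1/\alpha$. By induction over events, the state at each of them has a density with respect to flux measure, so grazing and simultaneous events have probability zero. The process is therefore well defined. Moreover,
$$\text{every moment of the number of events and of the maximal energy is at most a power of }1/\varepsilon.\tag{2}$$

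The hierarchy is
$$\Big(\partial_t+\sum_iv_i\cdot\nabla_{x_i}\Big)F_k=\sum_i(C_i^+-C_i^--D_i)F_{k+1}-\gamma\sum_Ia(z_I)F_k,\tag{3}$$
where, showing only the variables involved,
$$\begin{aligned}
C_i^+F&=(1-\alpha)\int((v_*-v_i)\cdot\omega)_+F(x_i,v_i',x_i+\varepsilon\omega,v_*')\,d\omega\,dv_*,\\
C_i^-F&=\int((v_*-v_i)\cdot\omega)_-F(x_i,v_i,x_i+\varepsilon\omega,v_*)\,d\omega\,dv_*,\\
D_iF&=\gamma\mu\int a(z_i,z_*)F(z_i,z_*)\,dz_*.
\end{aligned}$$
At a contact, the post-collisional value of $F_k$ is $1-\alpha$ times the pre-collisional value. At the wall, $F_k$ satisfies the condition in (1) in each variable, with an extra factor $1-\alpha$.

To derive this, follow $\sum\varphi(t,z_{i_1},\dots,z_{i_k})$ along a trajectory and take expectations. An event involving no member of a tuple does not change its term, which is why $F_{k+2}$ is absent. Collisions with outside particles and removals at rate $\gamma$ give interior sources. Collisions within the tuple and wall hits give boundary terms. All are integrable by (2). Thus $F_k$ is absolutely continuous along almost every characteristic, and Green's formula identifies its boundary values with the densities of the expected numbers of events relative to flux measure. Inserting this identification for $F_{k+1}$ into the sources, and using $\mu\varepsilon^2=1$, gives (3).

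For an event $\mathcal G$, define $F_k^{\mathcal G}$ by inserting $\mathbf 1_{\mathcal G}$ in the expectation. Define its values on the incoming boundary (just before a collision or wall hit) in the same way, as flux densities. A continuous upper bound for $F_k^{\mathcal G}$ on a time interval also holds on the incoming boundary. Indeed, each passage can be counted by the time spent in a thin layer before the boundary, and Fatou's lemma applies.

## 3. The expansion

### Raw and centred lines

We call the indices of a correlation function *lines*. For disjoint sets $R$ of *raw* lines and $H$ of *centred* lines, let
$$G_{R,H}=\sum_{A\subset H}(-1)^{|H\setminus A|}f^{\otimes(H\setminus A)}F_{R\cup A}.$$
Then
$$G_{R,H\cup\{i\}}=G_{R\cup\{i\},H}-f(z_i)G_{R,H}.\tag{4}$$

A variable can thus be raw ($\mathsf r$), centred ($\mathsf c$), or the argument of a factor $f$ ($\mathsf f$), and (4) reads $\mathsf r=\mathsf c+\mathsf f$. Write $C_i^\pm[p,q]$ and $D_i[p,q]$ for the operators applied to $G$ with $z_i$ of kind $p$ and an additional variable $z_*$ of kind $q$. Let $p_i$ be the kind of line $i$. Where no two lines overlap, (1) and (3) give
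$$\begin{aligned}
\Big(\partial_t+\sum_i v_i\cdot\nabla_{x_i}\Big)G=\sum_i\Big\{&C_i^+[\mathsf c,\mathsf c]+C_i^+[\mathsf c,\mathsf f]+C_i^+[\mathsf f,\mathsf c]-C_i^-[p_i,\mathsf c]\\
&-\mathbf 1_{i\in H}C_i^-[\mathsf f,\mathsf c]-D_i[\mathsf r,\mathsf r]+S_{p_i}(z_i)G^{\setminus i}\Big\}\\
&-\sum_iL(z_i)G-\gamma\sum_Ia(z_I)G^I .
\end{aligned}\tag{5}$$
Here $G^{\setminus i}$ has line $i$ deleted, $G^I$ has the lines of $I$ made raw, and
$$L=C^-(1\otimes f)\ge0,\qquad S_{\mathsf r}=C^+(f\otimes f),\qquad S_{\mathsf c}=(C^+-C^-)(f\otimes f)-Q(f,f).$$
We number the terms in braces from 1 to 7.

Both sources are bounded by $C(1+|v|)M_{\theta_0}$. Since $f$ is continuous, $S_{\mathsf c}\to0$ locally uniformly. We can therefore choose $\eta=\eta_\varepsilon\to0$, with $\eta\ge\varepsilon^{1/200}$, such that
$$|S_{\mathsf c}|\le\eta M_{2\theta_0}\qquad\text{when }\operatorname{dist}(x,\partial\Omega)\ge\eta.\tag{6}$$

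At time zero, for a configuration without overlaps, $F_k(0)=f_0^{\otimes k}\,\mathbb E\prod_i\chi_i$. Here $\chi_i$ indicates that the ball $B(x_i,\varepsilon)$ contains no centre of the gas. Hence $|G_{R,H}(0)|/f_0^{\otimes(R\cup H)}$ is at most the probability that all the balls with $i\in H$ are occupied. We can select at least $|H|/125$ disjoint balls among them. Since $F_j(0)\le f_0^{\otimes j}$, we obtain
$$|G_{R,H}(0)|\le(C\varepsilon)^{|H|/125}f_0^{\otimes(R\cup H)}\le\eta^{|H|}f_0^{\otimes(R\cup H)}.\tag{7}$$

### Histories

We write Duhamel's formula for $g=G/M^{\otimes(R\cup H)}$ as an expectation over a random *history* with a signed weight $W$. The history starts from $k$ root lines at time $t\le T$ and runs backward. Let $u$ be the elapsed time. When discussing its motion, we reverse all velocities so that the lines move forward in $u$. The rules are as follows.

**Nodes.** Each line has an exponential clock of rate one. When it rings, we choose one of the seven terms uniformly, and call this a *node* of that type.

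- In types 1–5, insert a particle with standard Gaussian velocity $v_*$ at $x_i+\varepsilon\omega$, where $\omega$ is uniform on the hemisphere carrying the kernel. In types 1–3, scatter it with particle $i$.
- In type 6, insert it instead at a uniform point of $B(x_i,\rho)$.
- In types 1–6, assign the kinds shown in (5) and delete any particle of kind $\mathsf f$. In type 7, delete line $i$.

Multiply $W$ by the coefficient of the term in the equation for $g$, divided by the sampling density. We regard the parent line as ending at the node. The at most two lines that come out are its children. The children in types 1–3, and the inserted line in types 4–5, are called *fresh*. Every node of type 1–5 has a fresh line, and fresh lines are born centred. An insertion outside $\Omega$, or type 5 on a raw line, *kills* the history: it ends with $W=0$.

**Contacts.** To *resolve* a centred line, toss a fair coin. Either make the line raw and multiply $W$ by $2$, or delete it and multiply $W$ by $-2f/M$. This samples (4). Whenever lines touch while approaching, or overlap, resolve the centred ones among them. Overlaps can arise only at a node or at $u=0$. Two overlapping raw lines kill the history. Two touching raw lines kill it with probability $\alpha$, and otherwise scatter.

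**Removal attempts.** Each set $I$ of one or two lines undergoes a removal attempt at rate $\gamma a(z_I)$. Its centred lines are resolved. If no line is deleted, the history is killed.

**Bounces.** A line reaching the wall with velocity $v$ undergoes a removal attempt with probability $\alpha$. Otherwise it receives an inward velocity $w$ with density $(2\pi)^{-1}M(w)|w\cdot\nu|$, and $W$ is multiplied by $2\pi m_x(v)/M(v)$.

**Free motion.** Multiply $W$ by $\exp\int\sum_i(1-L(z_i))\,du$. The term $1$ compensates for the clocks.

Let $n(u)$ be the number of nodes so far, and let $e_0=\sum|v_i|^2$ over the roots. Define
$$Y(u)=e_0+\sum_{\text{insertions}}|v_*|^2+\sum_{\text{bounces}}(1+|w|^2).$$
By conservation of energy, $Y$ bounds the sum of $|v|^2$ over the current lines, the deleted particles and the arrivals at the wall.

Fix $\lambda\ge1$ and $B=(\log\frac1\varepsilon)^p$ with $p\ge5$, and assume $k\le B$. We *stop* the history as soon as
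$$n(u)\ge Be^{\lambda u}\qquad\text{or}\qquad Y(u)>B^2,$$
just after the responsible node or bounce and before resolving overlaps. A history that reaches $u=t$ without being stopped or killed is *complete*. Every history has $O(B)$ nodes. Constants in $O(\cdot)$ may depend on $\lambda$, but constants denoted $C$ do not depend on $\lambda$ or $p$.

Let $g_{\rm end}$ be the function $g$ of the remaining lines, evaluated at the final time and configuration. Then
$$g(t,z_1,\dots,z_k)=\mathbb E[Wg_{\rm end}].\tag{8}$$
This is Duhamel's formula for (5), applied up to the next event and iterated. Two rules need comment. For removal attempts, write
$$-\gamma aG^I=-\gamma aG+\gamma a(G-G^I).$$
By (4), $G-G^I$ is the sum of the resolutions in which some line is deleted. For a centred line at the wall, the boundary conditions of $F$ and $f$ give $G=(1-\alpha)\mathcal KG-\alpha f(z_i)G^{\setminus i}$, where $\mathcal K$ is the wall operator in (1).

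The iteration is finite. There are $O(B^2)$ nodes, bounces, resolutions and removal attempts. Between them the lines follow the hard-sphere flow of $\mathbb R^3$, which has finitely many collisions [14]. All terms are integrable, by the operator bounds in the proof of Proposition 6 below.

### A pathwise bound

We call each of the following a *small factor*:

- a node of type 6;
- a node of type 7 on a centred line at distance at least $\eta$ from the wall;
- a centred line reaching physical time zero.

Put
$$W_\theta=e^{7\theta Y}\prod_{\text{nodes}}(1+|v_{\rm parent}|).$$
A complete history with $n$ nodes and $s$ small factors satisfies
$$|Wg_{\rm end}|\le C^{k+n}\eta^sW_{\theta_0}.\tag{9}$$
Indeed, each kernel is at most $C(1+|v_{\rm parent}|)e^{\theta_0|v_*|^2}$. Each deleted or final particle costs at most $Ce^{2\theta_0|v|^2}$. For $\theta_0\le\frac14$, each bounce costs at most $e^{3\theta_0+\theta_0|v|^2/2}$. Clocks and coins cost $C^{k+n}$. The factor $\eta^s$ comes from (6), (7) and $\gamma\mu\rho^3\le\eta$.

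In the same way, if the final function $G$ is bounded by $K'M_\theta$ per line, with $\theta\ge\theta_0$, the bound is $C(K')^{k+n}W_\theta$.

Note that the law of the history does not depend on $f$ or $\Theta$.

## 4. Mechanical estimates

Call a time *crowded* if two lines are within distance $\rho$ of each other, or a line is within $\rho$ of the wall. Call it *degenerate* if some $a(z_I)$ equals $1$.

**Lemma 1.**

(a) *There is a random variable $U\ge0$ with $\mathbb Ee^{cU}\le C$ such that*
$$Y\le C\Big(e_0+\sum|v_*|^2+U+k+n\Big).$$
*These constants depend only on $\Omega$ and $T$.*

(b) *Before stopping, every line has speed at most $B$, and its velocity has total variation $O(B^4)$.*

(c) *Before stopping, the crowded non-degenerate times have measure at most $\varepsilon^{0.08}$.*

*Proof.* At most $b=k+n$ particles are ever present. For convex $h$ and even convex $\psi$, consider
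$$\Phi=\sum_ih(x_i)+\sum_{i<j}\psi(x_i-x_j).$$
At a collision, $v_i$ and $v_j$ change by $\pm q\omega$, where $\omega=(x_i-x_j)/\varepsilon$ and $q\ge0$. Since gradients of convex functions are monotone, $\Phi'$ jumps by at least $2q\,\omega\cdot\nabla\psi(\varepsilon\omega)\ge0$. So $\Phi$ is convex in $u$ between bounces, insertions and deletions.

First take $h=0$ and $\psi(x)=|x|$. Then $|\Phi'|\le b^2\sqrt Y$. An insertion or deletion changes $\Phi'$ by at most $2b\sqrt Y$. All bounces together change it by at most $b\sum(|v|+|w|)\le2bY$. Therefore
$$\sum_{\text{collisions}}q\le Cb^2(1+Y).\tag{10}$$
This proves (b).

Next take $h=\xi$ and $\psi=0$. Now $\Phi'$ increases at rate at most $CY$ in free motion, and by at most $C\varepsilon q$ at a collision. At a bounce it drops by at least $c|w\cdot\nu|$. Insertions, deletions and the endpoint values contribute at most $C\sqrt{bY}$ in total. By (10),
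$$\sum_{\text{bounces up to }u}|w\cdot\nu|\le C\Big(\sqrt{bY(u)}+\int_0^uY+\varepsilon b^2(1+Y(u))\Big).$$
In order of use, and in local frames, the wall velocities $w_j$ are i.i.d. Choose $A$ so that $1+|w|^2-A|w\cdot\nu|$ has negative mean, and set
$$U=\sup_{m\ge0}\sum_{j\le m}\big(1+|w_j|^2-A|w_j\cdot\nu|\big).$$
This is the maximum of a random walk with negative drift and exponentially integrable steps, so it has an exponential moment. By definition,
$$Y\le e_0+\sum|v_*|^2+U+A\sum|w\cdot\nu|.$$
Insert the previous estimate. Since $\varepsilon b^2\to0$, Young's inequality and Gronwall's lemma give (a).

Finally take $h=e^{\xi/\rho}$ and $\psi(x)=(\rho^2+|x|^2)^{1/2}$. Then $0\le\Phi\le Cb^2$, and $\Phi''\ge c\kappa^2/\rho$ at crowded non-degenerate times.

Suppose a convex function with values in $[0,A']$ has second derivative at least $\beta$ on a set of measure $m$. On one side of its minimum that set has measure at least $m/2$, and integrating twice gives $A'\ge\beta m^2/8$. Apply this on each of the $O(B^2)$ intervals of convexity. The total measure is $O(B^3\sqrt\rho/\kappa)=O(B^3\varepsilon^{0.085})$, which proves (c). ∎

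**Lemma 2.** *There are $\theta_*>0$ and $C_1\ge1$, depending only on $\Omega$ and $T$, such that for $0<\theta\le\theta_*$ and every event $\mathcal A$ on which the history has exactly $n$ nodes,*
$$\mathbb E[W_\theta;\mathcal A]\le C(\theta)^{k+n}e^{C_1\theta e_0}\,\mathbb P(\mathcal A)^{1/4}.$$

*Proof.* The process
$$\mathcal M=\prod_{\text{nodes}}(1+\theta|v_{\rm parent}|^2)\,\exp\Big(-\theta\int\sum_i|v_i|^2du\Big)$$
is a nonnegative local martingale, so $\mathbb E\mathcal M\le1$. Also $W_\theta\le C(\theta)^n\mathcal M^{1/2}e^{(7+T/2)\theta Y}$. Apply Hölder's inequality with exponents $2,4,4$, and bound the exponential moment of $Y$ by Lemma 1(a). ∎

We now fix $\theta_0$. Put $\theta_j=C_1^j\theta_0$ for $j=1,2,3$, and choose $\theta_0$ so that $2\theta_3\le\min(\theta_*,\frac14)$.

## 5. Complete histories

Nodes of types 1–6 are called *branching*. A *leaf* is a branching node with no branching descendant. Let $\mathcal A_{n,\ell}$ be the event that there are $n$ nodes and $\ell$ leaves.

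Label the lines by the vertices of $k$ infinite binary trees, and label each node by its parent line. We may draw all random variables in advance, independently for each label, and for each pair of labels in the case of pair removal attempts.

**Lemma 3.** *For every $A\ge1$ there is $A'=A'(A,T)$ such that $\mathbb P(\mathcal A_{n,\ell})\le(2A)^kA^{-n}(A')^\ell$.*

*Proof.* If there are $n'$ branching nodes, then $n\le2n'+k$. Clock densities are at most one. So the probability of a given forest of branching nodes is at most the volume of its admissible node times. Summing over forests gives
$$\mathbb E[A^{2n'}(A')^{-\ell}]\le(1+y(T))^k,\qquad y'=A^2(1/A'+2y+y^2),\quad y(0)=0.$$
The three terms correspond to nodes with zero, one and two branching children. For large $A'$ we have $y(T)\le1$. ∎

The next lemma is the main estimate.

**Lemma 4.** *There is $\delta_\varepsilon\to0$ such that, uniformly in $t$, in $k\le B$ and in almost every root configuration,*
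$$\mathbb P(\mathcal A_{n,\ell},\ \text{complete, fewer than }\ell/2\text{ small factors})\le C^{k+n}\delta_\varepsilon^\ell .$$

*Proof.* Put $V=B^5$, $\sigma=\varepsilon^{0.005}$, $r_0=\varepsilon^{0.99}$ and $r_1=\varepsilon^{0.98}$. The *free path* of a fresh line is the trajectory it would follow alone, up to $u=T$, using its own wall velocities. Its straight pieces are called *flights*.

**Step 1: a free path avoids a given curve.** Given the state $(x,v)$ of the parent, the initial velocity of a fresh line lies in a set $S$ with probability at most $C|S|^{1/3}$. For types 4–5 this is clear. For types 1–3, the outgoing velocities are unchanged by $\omega\to-\omega$, so we may take $\omega$ uniform on the sphere. Given $\omega$, the vector $v'-v$ has bounded density on $\mathbb R\omega$, and $v_*'-v$ has bounded density on $\omega^\perp$. Averaging over $\omega$ gives densities at most $C|v'-v|^{-2}$ and $C|v_*'-v|^{-1}$, and the bound follows. The same bound holds for the velocity of each later flight, given the earlier ones.

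Call a piecewise linear curve $y$ on $[0,T]$ *tame* if its speed and the total variation of its velocity are at most $V$. By Lemma 1(b), each line of a history is tame once we extend its position by constants before its birth and after its end.

Consider a flight starting at time $u_0$ from $x$. For a first flight we take $x$ to be the parent's position, which is within $\varepsilon$ of the true start. Call the flight *dangerous* for $y$ if its velocity $w$ satisfies $|w|\le V$ and
$$|w-y'(u)|\le\kappa\ \text{ for some }u,\qquad\text{or}\qquad|x+rw-y(u_0+r)|\le\sigma r\ \text{ for some }r\ge r_0.$$

The first set of velocities has volume at most $CV\kappa^2$. For the second, use the grid $r=r_0(1+\sigma/V)^j$. The inequality implies the same one, with $4\sigma$ in place of $\sigma$, at the preceding grid point. So this set is covered by $C(V/\sigma)\log\frac1\varepsilon$ balls of radius $4\sigma$. Hence
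$$\mathbb P(\text{a given flight is dangerous for a given tame curve})\le\varepsilon^{0.0031}.\tag{11}$$

A non-dangerous flight of speed at most $V$ has the following properties.

1. Its velocity is never within $\kappa$ of $y'$.
2. After time $r_0$ from its start, it is farther than $\varepsilon$ from $y$, because $\sigma r_0\gg\varepsilon$.
3. If it lasts at least $r_1$, it ends at distance at least $\sigma r_1/2$ from $y$.
4. If it starts at distance at least $\sigma r_1/2$ from $y$, it is also farther than $\varepsilon$ from $y$ during the first $r_0$, because $\sigma r_1\gg Vr_0$.

**Step 2: irregular nodes.** Call a node *irregular* if the configuration just before it is crowded, or if it occurs within time $r_0$ after the previous node.

At degenerate times, removal attempts occur at rate at least $\gamma$. Each one deletes a line or kills the history, so there are $O(B)$ of them. The degenerate times therefore have measure at most $\gamma^{-1/2}$, except with probability $e^{-\sqrt\gamma/2}$.

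Until that measure is reached, Lemma 1(c) bounds the integrated rate of irregular nodes by
$$O(B)\big(\varepsilon^{0.08}+\gamma^{-1/2}+Br_0\big)\le\varepsilon^{0.02}.$$
A counting process makes $q$ jumps within integrated rate $x$ with probability at most $x^q/q!$. So for $1\le q=O(B)$,
$$\mathbb P(\text{at least }q\text{ irregular nodes})\le2\varepsilon^{0.02q}.\tag{12}$$

**Step 3: defective nodes.** Call a node of type 1–5, with insertion inside $\Omega$, *defective* if one of the following holds.

- (i) One of its free paths has more than $B$ flights, a speed outside $(\kappa,2B]$, a wall-to-wall flight of duration less than $r_1$, or a removal attempt at a bounce.
- (ii) One of its free paths is within $\eta$ of the wall when the clock of that line rings.
- (iii) It has two fresh lines, and either $|v-v_*|\le\sigma$, or a flight of one that starts at the wall is dangerous for the free path of the other.

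Given the parent's state, this has probability at most some $\delta'_\varepsilon\to0$, for the following reasons. A flight from the wall lasts at least $c|w\cdot\nu|/|w|^2$. These lower bounds are positive and i.i.d., so the expected number of flights is bounded. Wald's identity and the velocity bound of Step 1 then handle (i). By uniform convexity, a flight of speed $|w|$ spends time at most $C\sqrt\eta/|w|$ within $\eta$ of the wall. Together with $\mathbb E|w|^{-1}<\infty$ for wall velocities, and probability $O(\eta^{1/4})$ that the first speed is below $\eta^{1/4}$, this handles (ii). For (iii), condition on the other path and use (11).

Reveal the nodes chronologically, and at each node reveal the clocks and wall variables of its children. This gives
$$\mathbb P(n\text{ nodes, at least }q\text{ of them defective})\le2^n(\delta'_\varepsilon)^q.\tag{13}$$

**Step 4: the remaining leaves.** Call a leaf *clean* if it has type 1–5, is not defective, and neither it nor the chronologically next node is irregular. An *interaction* is a contact of approaching lines, an overlap, or a pair removal attempt.

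The two free paths of a clean leaf do not interact with each other. They start far enough from the wall that their first flights last at least $r_1$, and they separate at relative speed greater than $\sigma$. At the first wall hit of either, they are thus at least $\sigma r_1$ apart. From then on, apply properties 1–4 successively to the flights of the path that hit first.

Call a clean leaf *struck* if one of its fresh lines interacts with a line that is not one of its fresh lines. If a clean leaf is not struck, its fresh lines are never resolved. In a complete history, each of them reaches time zero, or ends at a node of type 7 at distance more than $\eta$ from the wall. So this leaf supplies a small factor. So does each leaf of type 6, and different leaves supply different factors.

At the first interaction of a struck leaf, one of its flights is dangerous for the other line involved, and this depends only on that line's curve up to the interaction. For a removal attempt this follows from property 1. For a contact or overlap, note that none can occur within $r_0$ of the leaf: the other lines start at distance more than $\rho$ from the parent, no line is born, and in type 4 the continuing parent moves freely away. Properties 2–4 cover all later times.

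**Step 5: many struck leaves are unlikely.** Condition on all the node types, and fix an ordered list of distinct labels $p_1,\dots,p_q$ with types 1–5. The *block* of $p_i$ consists of its variables $\omega,v_*$ and the wall velocities of its fresh lines.

Let $\mathfrak h_i$ be the history in which the nodes $p_i,\dots,p_q$ insert nothing and have no fresh lines. At those nodes the parent continues in type 4 and simply ends otherwise. The history $\mathfrak h_i$ does not depend on the blocks of $p_i,\dots,p_q$, and Lemma 1(b) applies to it.

Let $\mathcal E_i$ be the event that $p_i$ occurs in $\mathfrak h_i$, and that one of the first $B$ flights of one of its free paths is dangerous for a line of $\mathfrak h_i$. Here the free paths are built from the parent's state in $\mathfrak h_i$ and the block of $p_i$. By (11), $\mathcal E_i$ has probability at most $\varepsilon^{0.003}$ given everything except that block. The events $\mathcal E_j$ with $j<i$ do not depend on that block. Integrating the blocks in decreasing order gives
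$$\mathbb P\Big(\bigcap_{i\in J}\mathcal E_i\Big)\le\varepsilon^{0.003|J|}\qquad(J\subset\{1,\dots,q\}).$$

Suppose now that $p_1,\dots,p_q$ are struck leaves of a complete history, ordered by their first interaction times $u_1\le\dots\le u_q$. Before $u_i$, the fresh lines of $p_i,\dots,p_q$ have affected no other line. So up to $u_i$, the other lines coincide with those of $\mathfrak h_i$, including the position of any line born at $u_i$. (The history $\mathfrak h_i$ has not stopped, since its counters $n$ and $Y$ are no larger.)

If $p_i$ interacts at $u_i$ with one of these lines, then $\mathcal E_i$ holds by Step 4. Otherwise it interacts with a fresh line of some $p_j$ with $j>i$. This cannot be the birth of that line, since $p_j$ is not irregular. It is therefore an event involving exactly two existing lines, and almost surely the only event at that instant. Then $u_j=u_i$, so $j=i+1$, and $\mathcal E_{i+1}$ holds.

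Thus at least $q/2$ of the events $\mathcal E_i$ hold. There are at most $4^{k+n}$ label sets of $n$ nodes, so
$$\mathbb P(\text{complete},\ n\text{ nodes, at least }q\text{ struck leaves})\le4^{k+n}(2n)^q\varepsilon^{0.0015q}\le4^{k+n}\varepsilon^{0.001q}.\tag{14}$$

**Conclusion.** Each irregular node prevents at most two leaves from being clean. So if there are fewer than $\ell/2$ small factors, then the number of irregular nodes, of defective nodes, or of struck leaves is at least $\ell/8$. Now apply (12), (13) and (14). ∎

**Proposition 5.** *The complete histories with $\ell$ leaves contribute to $|G_{R,H}(t)|$ at most $C^k\tilde\delta_\varepsilon^{\,\ell}M_{\theta_1}^{\otimes k}$, where $\tilde\delta_\varepsilon\to0$. In particular, all complete histories together contribute at most $K_0^kM_{\theta_1}^{\otimes k}$, where $K_0=K_0(\Omega,T,K)$.*

*Proof.* Split $\mathcal A_{n,\ell}$ according to whether there are at least $\ell/2$ small factors. By (9) and Lemmas 2 and 4, its contribution is at most
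$$C^{k+n}\big(\eta^{\ell/2}+\delta_\varepsilon^{\ell/8}\big)\,\mathbb P(\mathcal A_{n,\ell})^{1/8}M_{\theta_1}^{\otimes k}.$$
Apply Lemma 3 with $A=(2C)^8$ and sum over $n$. ∎

## 6. Stopped histories

Let $K_1\ge K$ be a constant, to be fixed in Section 7. We say that $\mathbf H(t,\beta)$ holds if there is an event $\mathcal G$ for the annihilating gas such that
$$\mathbb P(\mathcal G^c)\le e^{-\beta},\qquad F_j^{\mathcal G}(s)\le K_1^jM_{\theta_2}^{\otimes j}\quad\text{for all }s\le t,\ j\le\beta.$$

**Proposition 6.** *Assume $\mathbf H(t,B^5)$. If $\lambda$ is large enough, depending on $K_1$, then for $k\le\sqrt B$ the stopped histories contribute to $G_{R,H}(t)$ a function of $L^1$ norm at most $e^{-B/2}$.*

*Proof.* In the final function $G$, split each $F_j$ as $F_j^{\mathcal G}+F_j^{\mathcal G^c}$. Call the two resulting parts $G'$ and $G''$.

*The part $G'$.* It is bounded by $(K+K_1)M_{\theta_2}$ per line, also on the incoming boundary. In this paragraph $C$ may depend on $K_1$.

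Suppose the first stopping rule applies at time $u$, with $n$ nodes. Then $n\ge Be^{\lambda u}$, while the integrated node rate is at most
$$\int_0^u2Be^{\lambda u'}du'\le 2n/\lambda.$$
This has probability at most $(2e/\lambda)^n$. For the second rule, use $W_{\theta_2}\le e^{-7\theta_2B^2}W_{2\theta_2}$. By Lemma 2, the total contribution is at most
$$\Big(\sum_{n\ge B}C^{k+n}(2e/\lambda)^{n/4}+e^{O(B)-7\theta_2B^2}\Big)M_{2\theta_3}^{\otimes k}.$$
For large $\lambda$, its $L^1$ norm is at most $C^ke^{-B}$.

*The part $G''$.* There are $O(B)$ final lines and $N\le C\varepsilon^{-3}$. Weight $|G''|$ by $1+\sum|v_i|$. By (2) and the Cauchy–Schwarz inequality, its mass at each time and its total incoming boundary flux are at most
$$\varepsilon^{-O(B)}\,\mathbb P(\mathcal G^c)^{1/2}.$$

A history has $O(B^2)$ *steps*: nodes, bounces, resolutions and removal attempts. Fix the sequence of their types, of the lines involved and of the coin outcomes. There are $e^{O(B^3)}$ choices. Elastic collisions between raw lines are not counted as steps. After taking absolute values, the corresponding Duhamel term is a composition of positive operators applied to $|G''|$. We read it forward in physical time.

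Between steps, the operator is bounded by transport along the volume-preserving hard-sphere flow, absorbed at the wall, with a factor $1-\alpha$ per collision. It turns a source of total mass $m$ into a function with mass at most $m$ at each time. Its total incoming boundary flux is at most
$$m+m\sum_{j\ge0}(1-\alpha)^j\le2m/\alpha.$$

A step turns such a function, or its flux, into a new source. It involves only the following operations:

- elastic scattering or the wall law, both of which preserve flux;
- integration over some variables;
- adjoining at most $O(B)$ lines with density $f$, $S_{\mathsf r}$ or $|S_{\mathsf c}|$;
- multiplication by $\gamma$, $\mu$ or a relative speed.

Relative speeds are at most $2B$, except in the stopping step, where the velocity weight absorbs them. Since $B\ge\log\frac1\varepsilon$, each step and its transport multiply the mass by at most $e^{O(B)}$. The contribution of $G''$ therefore has norm at most $e^{O(B^3)-B^5/2}$. ∎

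## 7. Proof of the theorem

**Lemma 7.** *There are $K_1\ge K$ and $\tau>0$, depending only on $\Omega,T,K$, such that $\mathbf H(t,B^5)$ implies $\mathbf H(\min(t+\tau,T),B^{1/5})$.*

*Proof.* Apply Propositions 5 and 6 with all roots raw. For $j\le\sqrt B$ they give
$$F_j(t)\le K_0^jM_{\theta_1}^{\otimes j}+\mathcal R_j,\qquad\|\mathcal R_j\|_{L^1}\le e^{-B/2}.$$
The constant $K_0$ does not depend on $K_1$, which is what allows the induction to close.

On the set where $F_j(t)>2K_0^jM_{\theta_1}^{\otimes j}$ we have $F_j(t)\le2\mathcal R_j$. Let $\mathcal G_1$ be the event that at time $t$, for each $j\le\sqrt B$, no $j$-tuple of particles lies in that set. Then
$$\mathbb P(\mathcal G_1^c)\le2\sqrt B\,\mu^{\sqrt B}e^{-B/2}\le e^{-B/4},\qquad F_j^{\mathcal G_1}(t)\le2K_0^jM_{\theta_1}^{\otimes j}.$$

The *backward cluster* of a set of particles at time $s\ge t$ is obtained by following them back to time $t$. Whenever a particle being followed collides with another, we follow that one too. Let $F_{k,n}(s)$ be the part of $F_k^{\mathcal G_1}(s)$ coming from tuples whose cluster has exactly $k+n$ members.

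Decompose at the last collision between the tuple and an outside particle. Just before it, the enlarged $(k+1)$-tuple has the same cluster. Just after it, drop the requirement that no further interaction with outside particles occurs. Since $\mathcal G_1$ is determined at time $t$, the Markov property gives
$$F_{k,0}(s)\le\mathcal S_k(s-t)F_k^{\mathcal G_1}(t),\qquad F_{k,n}(s)\le\int_t^s\mathcal S_k(s-s')\sum_iC_i^+F_{k+1,n-1}(s')\,ds'.$$
Here $\mathcal S_k$ is the evolution of $k$ isolated particles, killed at their first removal. The same decomposition gives these inequalities for the incoming fluxes, so they can be iterated.

The iterated bound is an expectation over histories with exactly $n$ gain nodes and only raw lines, ending on $F_{k+n}^{\mathcal G_1}(t)$. The proofs of Lemmas 1(a) and 2 apply unchanged. No stopping is needed, because Lemma 1(a), applied up to each bounce, shows that the number of bounces is finite.

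The probability of $n$ nodes within time $\tau$ is at most $((k+n)\tau)^n/n!\le e^{k+n}\tau^n$. So for $k+n\le\sqrt B$ and $t\le s\le t+\tau$,
$$F_{k,n}(s)\le C^{k+n}\tau^{n/4}M_{\theta_2}^{\otimes k}\le2^{-n-1}K_1^kM_{\theta_2}^{\otimes k}.\tag{15}$$
Here $C$ depends only on $\Omega,T,K$, and the last inequality fixes $\tau$ and $K_1$.

Let $m=\lfloor B^{1/4}\rfloor$. Let $\mathcal G_2$ be the event that during this time step the cluster of every single particle has at most $m$ members. If it fails, then at its first failure two particles collide whose joint cluster has size in $(m,2m]$. The bound (15) with $k=2$ also holds on the incoming boundary, so
$$\mathbb P(\mathcal G_1\setminus\mathcal G_2)\le C\mu2^{-m}.$$

On $\mathcal G_2$, a tuple of $k\le m$ particles has a cluster of size at most $m^2\le\sqrt B$. Summing (15) over $n$ gives $F_k^{\mathcal G_1\cap\mathcal G_2}(s)\le K_1^kM_{\theta_2}^{\otimes k}$. The event $\mathcal G\cap\mathcal G_1\cap\mathcal G_2$ has the required properties, since $B^{1/4}\gg\log\frac1\varepsilon$. ∎

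The property $\mathbf H(0,\beta)$ holds for every $\beta$, because $F_j(0)\le f_0^{\otimes j}$. Start with $\beta=(\log\frac1\varepsilon)^{25^{J+1}}$, where $J=\lceil T/\tau\rceil$, and apply Lemma 7 $J$ times. This gives $\mathbf H(T,B^5)$ with $B=(\log\frac1\varepsilon)^5$.

**Convergence for the annihilating gas.** Fix $k\ge1$ and take all roots centred. By Propositions 5 and 6, the stopped histories and the complete histories with $\ell\ge1$ contribute $o(1)$ in $L^1$, uniformly in $t$.

When $\ell=0$, the only lines are the roots. Draw them independently with density proportional to $M$ on $\Omega\times\mathbb R^3$. By the estimates in Steps 1 and 3 of Lemma 4, the following hold with probability $1-o(1)$:

- the roots are farther than $\rho$ from each other and from the wall;
- their free paths have neither of the defects (i) and (ii);
- no flight of one root is dangerous for the free path of another.

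In that case no root is resolved, so a complete history contains a small factor. By (9) and Lemma 2, the contribution of $\ell=0$ has norm at most
$$C^k\eta+C^k\int M_{\theta_1}^{\otimes k}(Z)\,\mathbb P(\text{one of the three conditions fails}\mid Z)^{1/4}\,dZ.$$
This tends to zero by Hölder's inequality.

Hence $G_{\emptyset,H}\to0$ in $L^1$, uniformly in $t$, for every fixed nonempty $H$. Since
$$F_k=\sum_{H\subset\{1,\dots,k\}}f^{\otimes H^c}G_{\emptyset,H},$$
the annihilating gas has the limit stated in the theorem.

**Removing the annihilation.** The expected number of removals in $[0,T]$ is the expectation of
$$\alpha\cdot\#\{\text{collisions and wall hits}\}+\gamma\int_0^T\sum_Ia(z_I)\,dt.$$
Let $\mathcal G$ be the event in $\mathbf H(T,B^5)$. By (2), the contribution of $\mathcal G^c$ is at most $\varepsilon^{-C}e^{-B^5/2}$. The bounds on $F_1^{\mathcal G}$ and $F_2^{\mathcal G}$ show that the contribution of $\mathcal G$ is at most
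$$C\big(\alpha\mu+\gamma\mu\rho\kappa^3+\gamma\mu^2\rho^3\kappa^3\big)=C\big(\varepsilon+\varepsilon^{0.12}+\varepsilon^{0.06}\big).$$

Couple the two gases using the same initial configuration and the same wall variables. They coincide until the first removal. With probability $1-O(\varepsilon^{0.06})$ they therefore coincide on all of $[0,T]$, and then the original gas has finitely many events there.

The $k$-th correlation functions of the two gases differ in $L^1$ by at most
$$2\,\mathbb E\big[(N/\mu)^k;\ \text{a removal occurs in }[0,T]\big].$$
This tends to zero, because $F_j(0)\le f_0^{\otimes j}$ bounds every moment of $N/\mu$. The theorem follows. ∎
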